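\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{hypothesis}{Hypothesis}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\N}{\mathcal N}
\newcommand{\tv}{d_{\mathrm{TV}}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\Wig}{\mathsf{SpWig}}
\newcommand{\Cov}{\mathsf{SpCov}}
\newcommand{\PC}{\mathsf{PC}}
\newcommand{\PDS}{\mathsf{PDS}}
\newcommand{\Fr}{\mathrm F}
\DeclareMathOperator*{\avg}{avg}

\title{Computational Inequivalence of Spiked Models and Planted Clique\\ via Low-Degree Rigidity of Reductions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
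\maketitle

\begin{abstract}
We prove impossibility theorems for average-case reductions between planted problems. They hold for every polynomial-time reduction that maps signals to signals, as in the definition of Bresler and Harbuzova, and assume only the conjectured hardness of the source problem. We determine exactly which points in the hard region of the sparse Spiked Wigner Model reduce to which. We show that the Spiked Covariance Model with a weak spike and polynomially fewer samples than dimensions is equivalent to no hard Wigner point. For the same class of reductions, planted dense subgraph does not reduce to planted clique, and planted clique reduces neither to its hypergraph version, nor to a lower edge density, nor to a larger clique exponent.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Many statistical problems appear to need a much stronger signal once the statistician is limited to polynomial time. Average-case reductions explain one such gap by another, and they now connect planted clique to sparse PCA, community detection and many other problems \cite{BR13,HWX15,BBH18,BB19,BB20}. Most of these reductions go in one direction. Following \cite{BGP23}, Bresler and Harbuzova \cite{BH25} set the goal of sorting statistical problems into equivalence classes. They proved that the two standard models of sparse PCA, Spiked Covariance ($\Cov$) and Spiked Wigner ($\Wig$), are equivalent over a large range of parameters.

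A classification also has to show that different classes are different. This is a lower bound against all efficient reductions, and to our knowledge none was known for these problems under the usual polynomial-time hardness conjectures. When a reduction was missing, as in the open problems of \cite{HWX15,LZ20}, one could not tell whether it was undiscovered or nonexistent. This paper gives a method for proving such lower bounds.

\begin{theorem}[Informal Statement of Theorems \ref{thm:order}--\ref{thm:graph}]
Suppose sparse PCA and planted clique are hard where they are conjectured to be. Then elementary operations already achieve every reduction that exists between hard points of $\Wig$, and every reduction from planted dense subgraph to planted clique. The equivalence of $\Cov$ and $\Wig$ fails when there are polynomially fewer samples than dimensions.
\end{theorem}

\subsection{The Models}

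A planted problem has a null law $P_0$ and a law $P_u$ for each signal $u$. In the two spiked models, $u\in\R^d$ is uniform among the vectors with exactly $k$ nonzero entries, each equal to $\pm k^{-1/2}$.

\paragraph{Spiked Wigner Model.} We observe $Y=\lambda uu^\top+W$ with $W\sim\mathrm{GOE}(d)$. The off-diagonal entries of $W$ have variance $1$ and the diagonal entries have variance $2$. The null is $\lambda=0$.

\paragraph{Spiked Covariance Model.} We observe $Y=X+\sqrt\theta\,gu^\top\in\R^{n\times d}$, where $X$ and $g$ have independent $\N(0,1)$ entries. The rows are $n$ samples from $\N(0,I+\theta uu^\top)$, and the null is $\theta=0$. We put $\lambda=\theta\sqrt n$, which is the \emph{canonical correspondence} of \cite{BH25}.

\paragraph{Graph models.} In planted dense subgraph, $\PDS(d,k,p)$, the null is $G(d,1/2)$. The signal is a uniform $k$-set of vertices, inside which edges have probability $p\in(1/2,1]$. The case $p=1$ is planted clique. In $\PC_t(d,k,q)$ the null is the random $t$-uniform hypergraph of density $q\in(0,1)$. The signal is a set of at least $k$ vertices, inside which all hyperedges are present. The numbers $p$, $q$ and $t\ge2$ are constants.

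\subsection{Parametrization and Phase Diagrams}

A \emph{spiked problem} is a sequence of models, indexed by an infinite set of dimensions $d$, with
\[
k=d^{\alpha+o(1)},\qquad \lambda=d^{\beta+o(1)},\qquad n=d^{\gamma+o(1)}.
\]
Its \emph{point} is $\Wig(\alpha,\beta)$ or $\Cov(\alpha,\beta,\gamma)$. Unlike \cite{BH25}, we let $\beta$ denote the exponent of $\lambda$ in both models. We call a point \emph{hard} if
\[
0<\alpha<1,\qquad \alpha/2<\beta<\min\{\alpha,1/2\},
\]
and, for $\Cov$, also $\beta<\gamma/2$. The last condition makes $\theta$ tend to $0$, and it is automatic for $\gamma\ge1$.

\emph{Efficient} means randomized polynomial time with polynomially many bits of advice. As is usual in this area, algorithms may do exact real arithmetic and sample Gaussians. The \emph{advantage} of a test is the absolute difference between its acceptance probabilities on planted and null inputs. We use the non-uniform versions of two standard conjectures.

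\begin{hypothesis}[Sparse PCA]\label{h:spca}
For a spiked problem at a hard point, every efficient test has advantage $o(1)$.
\end{hypothesis}

\begin{hypothesis}[Planted clique]\label{h:pc}
If $k\le d^\alpha$ for a constant $\alpha<1/2$, every efficient test for $\PDS(d,k,1)$ has advantage $o(1)$.
\end{hypothesis}

Hypothesis \ref{h:spca} says that the accepted phase diagram is correct. Large parts of it have been derived from planted clique, for slightly different signal classes \cite{BBH18,BB19}, and it agrees with low-degree lower bounds \cite{DKWB}. Some hardness assumption is unavoidable, because a problem that can be solved reduces to every target.

\subsection{Average-Case Reductions}

Parameters of the target carry primes, and we always assume $d'\le d^{O(1)}$. For a spiked target we allow any signal $v$ with
\[
\|v\|_0\le k',\qquad 1/2\le\|v\|\le2,\qquad \|v\|_\infty\le\mathrm{polylog}(d')/\sqrt{k'}.
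\]
This is a slight enlargement of the relaxed signal class of \cite{BH25}. Our lower bounds do not use the last condition.

\begin{definition}[Reduction]\label{def:red}
A \emph{reduction with error $\epsilon$} from $(P_0,P_u)$ to $(Q_0,Q_v)$ consists of an efficient algorithm $R_\omega$ and a map $\phi$ into the target's signals such that
\[
\avg_{\omega,u}\Big[\tv\big(R_\omega(P_0),Q_0\big)+\tv\big(R_\omega(P_u),Q_{\phi(u,\omega)}\big)\Big]\le\epsilon .
\]
Here $\omega$ is a random string of polynomial length, and $R_\omega$ may use further randomness of its own.
\end{definition}

The definition in \cite[Appendix A]{BH25} is the special case with no $\omega$ and a guarantee for every $u$. Nothing is assumed about how $R_\omega$ works, and $\phi$ need not be efficiently computable.

A reduction between spiked problems has \emph{stretch} $c>0$ if $d'=d^{c+o(1)}$. For two points, $\mathcal P\preceq\mathcal Q$ means that some problem at $\mathcal P$ reduces to some problem at $\mathcal Q$, with error $o(1)$ and any stretch. Two points are \emph{equivalent} if each reduces to the other.

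\subsection{Our Results}

\begin{theorem}[Main Result 1: The Reducibility Order of $\Wig$]\label{thm:order}
Assume Hypothesis \ref{h:spca}. For hard points,
\[
\Wig(\alpha,\beta)\preceq\Wig(\alpha',\beta')\quad\Longleftrightarrow\quad \beta'\le\beta\ \text{ and }\ \beta'/\alpha'\le\beta/\alpha .
\]
A reduction with a prescribed stretch $c\ge1$ exists if and only if
\begin{equation}\label{e:stretch}
c\beta'\le\beta\qquad\text{and}\qquad c(\alpha'-\beta')\ge\alpha-\beta .
\end{equation}
The conditions remain necessary for reductions with any constant error $\epsilon<1$.
\end{theorem}

So $\log_d\lambda$ and $\log_k\lambda$ determine the order completely. No two distinct hard Wigner points are equivalent, and there is a continuum of pairwise incomparable ones.

\begin{theorem}[Main Result 2: $\Cov$ versus $\Wig$]\label{thm:cov}
Assume Hypothesis \ref{h:spca} and consider hard points.
\begin{enumerate}
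\item \textbf{(Uniqueness of the correspondence)} Equivalent points, of either model, have the same $(\alpha,\beta)$.
\item \textbf{(Few samples)} If $\gamma<1$, then $\Cov(\alpha,\beta,\gamma)\not\preceq\Wig(\alpha,\beta)$, so $\Cov(\alpha,\beta,\gamma)$ is equivalent to no hard Wigner point. With stretch $1$ there is no reduction in the other direction either.
\item \textbf{(Planted clique)} No problem at a hard point reduces with error $o(1)$ to $\PC_t(d',k',q)$ with $k'\ge t$.
\end{enumerate}
\end{theorem}

\begin{theorem}[Main Result 3: Reductions to Planted Clique]\label{thm:graph}
Assume Hypothesis \ref{h:pc}. Let $k\le d^\alpha$ with $\alpha<1/2$, and let $k'\to\infty$. If $\PDS(d,k,p)$ reduces to $\PC_t(d',k',q)$ with error $o(1)$, then
\[
p=1,\qquad t=2,\qquad q\ge1/2,\qquad k'=O\big(k\min\{1,d'/d\}\big).
\]
\end{theorem}

This is tight. For $p=1$, $t=2$ and $q\ge1/2$, deleting or adding vertices and then adding random edges achieves $k'=\lfloor\frac12k\min\{1,d'/d\}\rfloor$ whenever this tends to infinity.

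Within Definition \ref{def:red}, Theorem \ref{thm:graph} answers two published questions negatively. Hajek, Wu and Xu \cite{HWX15} asked whether hardness at density $1/2$ implies hardness at smaller constant densities; see also \cite{BBH18}. Luo and Zhang \cite{LZ20} asked whether hypergraphic planted clique is equivalent to planted clique. The theorem also shows that a reduction cannot remove any constant amount of noise from a dense subgraph, and cannot raise the exponent $\log_dk$.

\paragraph{Scope.} The theorems concern Definition \ref{def:red}. They do not cover reductions whose output signal also depends on the input noise or on private randomness. Nor do they cover reductions that make several queries, or whose output is only computationally close to the target. In particular, they do not refute logical implications between hardness conjectures.

\section{Overview of Ideas}

Information theory alone gives no obstruction. In the hard region the signal can be found in exponential time, so an inefficient reduction can output anything. The proofs must therefore use the efficiency of the reduction, which they do by running it inside a test for the source.

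\subsection{Efficient Statistics Are Polynomials of the Signal}

A hard instance can be made by adding a lot of noise to an instance with a stronger signal that is still hard. Averaged over this noise, an efficient statistic is close under the null to a polynomial of constant degree. Closeness can be tested efficiently, so it must persist on planted inputs. Hence every fixed moment of the output of a reduction is approximately a constant-degree polynomial of $\lambda uu^\top$.

The device of subtracting the low-degree part and applying noise is due to Nagda and Raghavendra \cite{NR25}. Their theorem on perturbed planted distributions is the closest precursor of our Proposition \ref{prop:poly}. Nagda and Wein \cite{NW26} developed the device for Gaussian models, using the Paley--Zygmund inequality as we do. Both papers bound the performance of tests. We use the idea to describe the output of a reduction, one signal at a time.

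\subsection{High Moments Give Monotone Quantities}

On null inputs the output is nearly Gaussian, so its Hermite polynomials should be orthonormal. After a reweighting that removes the total variation error, the coefficient matrices of our polynomials have bounded operator norm. On planted inputs, the moment of order $r$ must have size $\lambda'^r$ in a sparse direction. We bound how large such a polynomial of a random sparse vector can be in any sparse direction. Letting $r\to\infty$ removes all fixed polynomial losses and leaves sharp inequalities between exponents.

\subsection{Juntas for Graphs}

Planted clique is not a noisy version of a stronger instance. There we use instead the embedding of a smaller instance, as in Hirahara and Shimizu \cite{HS24}. We show that the probability of each output edge depends on only $O(1)$ planted vertices. Theorem \ref{thm:graph} follows by counting how many planted vertices are needed to produce a clique of constant size.

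\section{Notation and Organization of Paper}

We write $\E_0$ and $\E_u$ for expectation under $P_0$ and $P_u$, including the randomness of any algorithm involved. ``For most $u$'' means with probability $1-o(1)$ over $u$. The norm $\|\cdot\|$ is Euclidean for vectors and tensors and is the operator norm for matrices, while $\|\cdot\|_\Fr$ is the Frobenius norm. Implied constants may depend on everything that is fixed as $d\to\infty$. For a spiked source we put
\[
\mu=\lambda/k,\qquad \kappa=\max\{\lambda/k,\ \lambda/\sqrt d\},
\]
so that $\mu\le\kappa\le d^{-\Omega(1)}$ at a hard point. We let $m$ and $m'$ be the numbers of real coordinates of the source and the target. Thus $m=d(d+1)/2$ for $\Wig$ and $m=nd$ for $\Cov$.

Section \ref{sec:known} derives Theorem \ref{thm:order} and the first two items of Theorem \ref{thm:cov} from a monotonicity theorem. Sections \ref{sec:prelim}--\ref{sec:mono} prove that theorem and the third item. Section \ref{sec:graph} proves Theorem \ref{thm:graph}.

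\section{Reductions for $\Cov$ and $\Wig$: Known Results and Our Contributions}\label{sec:known}

\subsection{Existing Reductions}

Reductions from $\Wig$ to $\Cov$ appear in \cite{BBH18,BB19}. Bresler and Harbuzova \cite{BH25} gave the reverse reduction at the canonical correspondence for $\gamma\ge2$, and along part of the computational threshold for $\gamma\ge1$. They obtained equivalence throughout the hard region for $\gamma\ge3$. Within one model, the known operations are subsampling, padding and reflection cloning \cite{BBH18,BB19}. The following combination of them is not new. We include it to fix the parameters.

\begin{proposition}[Elementary Reductions]\label{prop:upper}
If two hard Wigner points satisfy \eqref{e:stretch} with $c\ge1$, there is a reduction between them with stretch $c$ and error $o(1)$.
\end{proposition}

\begin{proof}
Let $d_1=\lceil d^{1-\beta+c\beta'}\rceil\le d$. Put $\lambda'=\lambda d_1/d$ and $k_1=kd_1/d=d^{\alpha-\beta+c\beta'+o(1)}$. By \eqref{e:stretch} there is a power of two $b\ge1$ with $k_1b=d^{c\alpha'+o(1)}$. Let $k'=\lceil2k_1b\rceil$, and let $d'$ be the least multiple of $b$ that is at least $\max\{d^c,k'\}$.

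Keep the first $d_1$ rows and columns of the input. Place them in a $d'\times d'$ matrix using a random injection $\omega$, and fill the other entries with fresh GOE noise. Then conjugate by the block-diagonal orthogonal matrix $U$ whose blocks are normalized $b\times b$ Hadamard matrices. The null is mapped to $\mathrm{GOE}(d')$. The law $P_u$ is mapped to $\lambda'vv^\top+\mathrm{GOE}(d')$ with $v=Ux$, where $x$ has nonzero entries $\pm k_1^{-1/2}$ at random positions.

With high probability $x$ has $(1+o(1))k_1$ nonzero entries. Then $\|v\|=1+o(1)$ and $\|v\|_0\le k'$. A given block contains $L$ or more of these entries with probability at most $1/L!$. Taking $L=\lceil\log d\rceil$ and a union bound gives $\|v\|_\infty=O(\log d/\sqrt{k'})$.
\end{proof}

\subsection{Our Results: Quantities That Reductions Cannot Increase}

\begin{theorem}[Monotonicity]\label{thm:mono}
Assume Hypothesis \ref{h:spca}. Suppose a spiked problem at a hard point reduces to another such problem, with stretch $c$ and constant error $\epsilon<1$. Each of the two may belong to either model. Then:
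\begin{enumerate}
\item[(a)] $\beta'\le\beta$;
\item[(b)] $\beta'/\alpha'\le\beta/\alpha$;
\item[(c)] $c(\alpha'-\beta')\ge\alpha-\beta$;
\item[(d)] if the target is $\Wig$, then $2c\beta'\le\beta\lim\log_dm$;
\item[(e)] if the source is $\Wig$ and $\lim\log_dm'<2$, then $\beta'<\beta$.
\end{enumerate}
\end{theorem}

Part (c) is what one would predict by assuming that the subexponential running times of \cite{DKWB} are optimal. We need only hardness for polynomial time. Those running times are governed by $k/\lambda$, so comparing them does not give the other parts.

\begin{proof}[Proof of Theorem \ref{thm:order}]
The first pair of conditions is necessary by (a) and (b). Conditions \eqref{e:stretch} are necessary by (d) and (c), and they are sufficient by Proposition \ref{prop:upper}. If the first pair holds, then \eqref{e:stretch} holds with $c=\beta/\beta'\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}, items 1 and 2]
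Item 1 follows by applying (a) and (b) in both directions. A reduction from $\Cov(\alpha,\beta,\gamma)$ to $\Wig(\alpha,\beta)$ has $c\ge1$ by (c) and $2c\le1+\gamma$ by (d). This forces $\gamma\ge1$. In the other direction, $c=1$ gives $m'=d^{1+\gamma+o(1)}$, so (e) excludes $\gamma<1$.
\end{proof}

\section{Preliminaries}\label{sec:prelim}

We give symmetric matrices the inner product $\frac12\mathrm{Tr}(AB)$. Then $P_0=\N(0,I_m)$ in both models. Let $h_j$ be the orthonormal Hermite polynomials. The symmetric tensor $H_j(y)\in(\R^m)^{\otimes j}$ is defined by $\la H_j(y),a^{\otimes j}\ra=h_j(\la y,a\ra)$ for unit vectors $a$. We treat it as a column vector. We use the following standard facts \cite{OD14}, in which $G\sim\N(0,I_m)$.
\begin{itemize}
\item The map $T\mapsto\la T,H_j(G)\ra$ is an isometry from symmetric tensors onto the span of the Hermite polynomials of degree $j$.
\item For $0\le\rho\le1$, $\E H_j(\rho y+\sqrt{1-\rho^2}G)=\rho^jH_j(y)$. Also $\E H_j(x+G)=x^{\otimes j}/\sqrt{j!}$.
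\item (Hypercontractivity) A polynomial $f$ of degree $D$ in Gaussians or in uniform signs satisfies $\|f\|_{L^q}\le(q-1)^{D/2}\|f\|_{L^2}$ for $q\ge2$.
\end{itemize}
The linear map $\iota(A)=(A+A^\top)/\sqrt2$ is a contraction from $\R^d\otimes\R^d$ to the symmetric matrices. For a unit vector $v$, $\iota(v\otimes v)$ is a unit vector.

\begin{lemma}[Moments of the Source]\label{lem:mom}
There are matrices $\Lambda_j$ of norm $O(1)$, not depending on $u$, with the following property. For $\Wig$, $\E_uH_j=\lambda^j\Lambda_ju^{\otimes2j}$. For $\Cov$, $\E_uH_{2j}=\lambda^j\Lambda_ju^{\otimes2j}$ and $\E_uH_{2j+1}=0$.
\end{lemma}

\begin{proof}
For $\Wig$ take $\Lambda_j=\iota^{\otimes j}/\sqrt{2^jj!}$. For $\Cov$ we have $\E_uH_i=\theta^{i/2}\,\E[g^{\otimes i}]\otimes u^{\otimes i}/\sqrt{i!}$, up to the order of the factors. This vanishes for odd $i$. If $g'$ is an independent copy of $g$, then $\|\E g^{\otimes2j}\|^2=\E\la g,g'\ra^{2j}=O(n^j)$.
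\end{proof}

\begin{lemma}[A Probe for the Target]\label{lem:probe}
Fix an even $r\ge2$. Let $s=r$ for a $\Wig$ target and $s=2r$ for a $\Cov$ target. There is a matrix $\Gamma$ with $\|\Gamma\|\le1$ such that $\Phi(z)=\Gamma H_s(z)\in(\R^{d'})^{\otimes2r}$ satisfies the following, uniformly over signals $v$, with $\bar v=v/\|v\|$:
\begin{enumerate}
\item $\la\Phi(z),\bar v^{\otimes2r}\ra\ge-O(1)$ for every $z$;
\item $\la\Phi(z),\bar v^{\otimes2r}\ra=\Omega(\lambda'^r)$ on a set $\mathcal A_v$ with $Q_v(\mathcal A_v)=1-o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $\Wig$ take $\Gamma=(\iota^\top)^{\otimes r}$. Then $\la\Phi(z),\bar v^{\otimes2r}\ra=h_r(\bar v^\top z\bar v/\sqrt2)$. Under $Q_v$ the argument has law $\N(\lambda'\|v\|^2/\sqrt2,1)$. Both claims follow because $r$ is even and $\lambda'\to\infty$.

For $\Cov$, let $t(x)=(\|x\|^2-n')/\sqrt{2n'}$ for $x\in\R^{n'}$. Let $\pi_r$ be the orthonormal polynomial of degree $r$, with positive leading coefficient, for the law of $t(x)$ when $x$ is standard Gaussian. The moments of this law converge to those of $\N(0,1)$, so the coefficients of $\pi_r$ converge to those of $h_r$.

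The average over $O(n')$ of a polynomial of degree less than $2r$ is a polynomial in $t$ of degree less than $r$. Hence $\pi_r(t(x))$ is orthogonal to all polynomials of degree less than $2r$, and it equals $\la T,H_{2r}(x)\ra$ for a unit symmetric tensor $T$. Testing against $a^{\otimes2r}$ shows that $H_{2r}(z\bar v)=(I\otimes\bar v^\top)^{\otimes2r}H_{2r}(z)$. Let $\Gamma$ contract the sample indices against $T$. Then $\la\Phi(z),\bar v^{\otimes2r}\ra=\pi_r(t(z\bar v))$. Under $Q_v$ we have $\|z\bar v\|^2\sim(1+\theta'\|v\|^2)\chi^2_{n'}$, so $t(z\bar v)=\Omega(\lambda')$ with probability $1-o(1)$. Both claims follow as before.
\end{proof}

\section{Efficient Statistics Are Polynomials of the Signal}

\begin{proposition}[Low-Degree Rigidity]\label{prop:poly}
Assume Hypothesis \ref{h:spca}, and fix a spiked problem at a hard point and a constant $C$. There is a constant $D$ such that every efficient vector-valued algorithm $F$ with $\|F\|\le d^C$ satisfies, for most $u$,
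\[
\Big\|\E_uF-\sum_{j\le D}\widehat F_j\,\E_uH_j\Big\|\le1,\qquad\text{where }\widehat F_j=\E_0[FH_j^\top].
\]
\end{proposition}

It will matter that $D$ does not depend on the running time of $F$.

\begin{proof}
Choose $\eta>0$ such that multiplying $\lambda$ by $d^\eta$ gives a problem $(P^*_0,P^*_u)$ that is still at a hard point. Here $P^*_0=P_0$. Let $\rho=d^{-\eta}$ for $\Wig$ and $\rho=d^{-\eta/2}$ for $\Cov$. The map
\[
Y^*\mapsto Y=\rho Y^*+\sqrt{1-\rho^2}\,G
\]
sends $P^*_\star$ to $P_\star$ for $\star\in\{0,u\}$. Put $\bar F(y)=\E F(\rho y+\sqrt{1-\rho^2}G)$, and choose $D$ with $(2\rho)^{D+1}d^C=o(1)$.

\paragraph{Step 1: Under each law, $\bar F$ is close to some polynomial.}
Under either hypothesis, $(Y^*,Y)$ is jointly Gaussian. After centering, rotating and rescaling, it consists of independent pairs $(Y_i^*,Y_i)$ of standard Gaussians. Their correlations equal $\rho$, except in the spike direction of each row of $\Cov$. There the correlation is $\rho\sqrt{(1+d^\eta\theta)/(1+\theta)}\le2\rho$.

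Conditional expectation given $Y^*$ thus maps a product Hermite polynomial of degree $j$ in $Y$ to the same polynomial in $Y^*$, times a factor of at most $(2\rho)^j$. Let $p_\star$ be the projection of $\bar F$ in $L^2(P^*_\star)$ onto polynomials of degree at most $D$. Then
\begin{equation}\label{e:close}
\|\bar F-p_\star\|_{L^2(P_\star^*)}\le(2\rho)^{D+1}d^C=o(1),\qquad p_0=\sum_{j\le D}\rho^j\widehat F_jH_j .
\end{equation}

\paragraph{Step 2: The two polynomials agree on most inputs.}
Given $Y^*$, estimate $\bar F(Y^*)$ by averaging $d^{2C+1}$ runs of $F$. Evaluate $p_0(Y^*)$ from its polynomially many coefficients, stored as advice to inverse polynomial accuracy. Under either hypothesis, this gives $\|\bar F(Y^*)-p_0(Y^*)\|$ to within $1/20$ with probability $1-o(1)$. Accept if the estimate exceeds $1/5$.

By \eqref{e:close}, this test accepts null inputs with probability $o(1)$. By Hypothesis \ref{h:spca}, the same holds for planted inputs. So for most $u$ we have $\|\bar F-p_0\|\le1/4$ with $P_u^*$-probability $1-o(1)$. By \eqref{e:close} again, $X=\|p_u-p_0\|^2$ is at most $1/4$ with $P_u^*$-probability $1-o(1)$.

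\paragraph{Step 3: They agree in expectation.}
Write $\E^*_u$ for expectation under the Gaussian law $P_u^*$. Minkowski's inequality and hypercontractivity give $\E_u^*X^2\le9^D(\E^*_uX)^2$. By Paley--Zygmund, $X\ge\frac12\E^*_uX$ with probability at least $9^{-D}/4$. Step 2 then forces $\E_u^*X\le1/2$, so $\|\E_u^*p_u-\E_u^*p_0\|\le1$. Finally, $\E_u^*p_u=\E^*_u\bar F=\E_uF$ and $\rho^j\E_u^*H_j=\E_uH_j$.
\end{proof}

\section{Two Tools for the Null Case}

Closeness in total variation does not control moments. One can discard the excess mass of the output, but the weight that does so need not be efficient. The first lemma replaces it by an efficient weight. It is the boosting argument of Trevisan, Tulsiani and Vadhan \cite{TTV09}.

\begin{lemma}[Efficient Reweighting]\label{lem:filter}
Let $X$ be a random variable and $w_0$ a measurable function with values in $[0,1]$. Let $\psi_1,\dots,\psi_N$ be efficiently computable, with $\E\psi_i(X)^2\le L$. If $N$, $L$ and $1/\delta$ are polynomially bounded, there is an efficient $w$ with values in $[0,1]$ such that $|\E[(w-w_0)\psi_i]|\le\delta$ for all $i$.
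\end{lemma}

\begin{proof}
Start from $w=0$. While $\E[(w_0-w)\psi]>\delta$ for some $\psi\in\{\pm\psi_i\}$, replace $w$ by $w+\delta\psi/L$, clipped to $[0,1]$. Clipping does not increase $|w_0-w|$. Each step therefore lowers $\E(w_0-w)^2$ by at least $\delta^2/L$, and there are at most $L/\delta^2$ steps. The list of steps is the advice.
\end{proof}

The second lemma is a version of the level-$k$ inequalities \cite{OD14}. It is where the number of samples enters the argument.

\begin{lemma}[Correlations Between Two Gaussian Vectors]\label{lem:level}
Let $\nu$ be a nonnegative measure on $\R^m\times\R^{m'}$ whose marginals are at most the standard Gaussian measures. For fixed $j$ and $s$, the matrix $B=\int H_s(z)H_j(y)^\top\,d\nu(y,z)$ satisfies
\[
\|B\|\le1,\qquad\|B\|_\Fr^2=O\big(\min\{m^s,\ m'^{\,j}\}\big).
\]
\end{lemma}

\begin{proof}
The first bound is Cauchy--Schwarz. For the second, by symmetry it suffices to prove $\|B\|_\Fr^2=O(m^s)$.

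Let $K(x,y)$ be the density of $\N(x/2,\frac34I_m)$ with respect to $\N(0,I_m)$, evaluated at $y$. This kernel is symmetric, and so $K(x,y)\le(4/3)^{m/2}e^{\|x\|^2/2}$. Put $f(x)=\int K(x,y)H_s(z)\,d\nu$. Since $\E[K(G,y)H_j(G)]=2^{-j}H_j(y)$, we have $\E[f(G)H_j(G)^\top]=2^{-j}B$. Bessel's inequality gives $\|B\|_\Fr^2\le4^j\,\E\|f(G)\|^2$.

Fix $x$ and a unit vector $a$, and let $q=2+m+\|x\|^2$. By H\"older's inequality, the bound $\int K(x,y)\,d\nu\le1$, and hypercontractivity,
\[
|\la f(x),a\ra|\le\Big(\int|\la H_s(z),a\ra|^q\,d\nu\Big)^{1/q}\Big(\sup_yK(x,y)\Big)^{1/q}\le e\,q^{s/2}.
\]
Thus $\E\|f(G)\|^2\le e^2\,\E(2+m+\|G\|^2)^s=O(m^s)$.
\end{proof}

\section{Polynomials of a Random Sparse Vector}

Write $\xi=\sqrt k\,u$, so that $\lambda^ju^{\otimes2j}=\mu^j\xi^{\otimes2j}$. In the proofs of this section the coordinates of $\xi$ are independent. Each equals $1$ or $-1$ with probability $k/(2d)$ apiece, and is $0$ otherwise. Conditioning on $\|\xi\|_0=k$ recovers the true law. This event has probability at least $1/(d+1)$, because $k$ is the mode of the binomial distribution. \emph{So a statement that fails with probability $O(d^{-2})$ for independent coordinates holds for most $u$.}

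Let $\psi_1(x)=x$ and $\psi_2(x)=x^2-k/d$. The variables $\psi_1(\xi_i)$ and $\psi_2(\xi_i)$ are centered, uncorrelated and bounded by $1$, and they have variance at most $k/d$. Let $\Psi_\ell$ be the vector of all products $\prod_{i\in I}\psi_{\tau_i}(\xi_i)$ with $|I|=\ell$ and $\tau\in\{1,2\}^I$. It has at most $(2d)^\ell$ entries, and
\begin{equation}\label{e:Psi}
\|\E\Psi_\ell\Psi_\ell^\top\|\le(k/d)^\ell,\qquad\E\|\Psi_\ell\|^2\le(2k)^\ell .
\end{equation}

\begin{lemma}[Decomposition into Levels]\label{lem:decomp}
There are deterministic matrices $L_{j\ell}$ with
\[
\mu^j\xi^{\otimes2j}=\sum_{\ell=0}^{2j}L_{j\ell}\Psi_\ell,\qquad\|L_{j\ell}\|^2=O(\mu^\ell\kappa^{2j-\ell}).
\]
\end{lemma}

\begin{proof}
An entry of $\xi^{\otimes2j}$ is a product over its distinct indices. An index $i$ of odd multiplicity contributes $\psi_1(\xi_i)$, and one of even multiplicity contributes $\psi_2(\xi_i)+k/d$. Expand the product and group the terms by \emph{type}. A type records the partition of the $2j$ positions by equal indices, together with the blocks that contribute the constant $k/d$. There are $O(1)$ types.

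Consider a type with $t$ constant blocks and $\ell$ other blocks, so that $2j\ge\ell+2t$. It contributes a matrix applied to $\Psi_\ell$ whose nonzero entries equal $\mu^j(k/d)^t$. There is at most one such entry in each row, and there are at most $\ell!\,d^t$ in each column. The squared norm of this matrix is therefore at most
\[
\ell!\,\mu^{2j}(k^2/d)^t=\ell!\,\mu^\ell\,\mu^{2j-\ell-2t}(\lambda^2/d)^t\le\ell!\,\mu^\ell\kappa^{2j-\ell}.\qedhere
\]
\end{proof}

\begin{lemma}[Tails]\label{lem:tail}
Fix vectors $a_1,\dots,a_N$. With probability at least $1-d^{-2}$, every $i$ satisfies
\[
|\la a_i,\Psi_\ell\ra|\le e\,2^\ell(\log N+2\log d)^{\ell/2}\|a_i\|.
\]
\end{lemma}

\begin{proof}
Given $\xi$, draw signs $(\varepsilon_{i1},\varepsilon_{i2})$ independently for each $i$, with probabilities
\[
\tfrac14\big(1+\tfrac12\varepsilon_{i1}\psi_1(\xi_i)+\tfrac12\varepsilon_{i2}\psi_2(\xi_i)\big).
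\]
Marginally these are $2d$ independent uniform signs, and $\E[\varepsilon_{i\tau}\mid\xi]=\psi_\tau(\xi_i)/2$. Hence $\la a,\Psi_\ell\ra=2^\ell\,\E[f(\varepsilon)\mid\xi]$ for a polynomial $f$ of degree $\ell$ with $\|f\|_{L^2}=\|a\|$. Jensen's inequality and hypercontractivity give $\|\la a,\Psi_\ell\ra\|_{L^q}\le2^\ell q^{\ell/2}\|a\|$. Apply Markov's inequality with $q=\log N+2\log d$, and take a union bound.
\end{proof}

\begin{proposition}[Size in Sparse Directions]\label{prop:size}
Fix $r$ and $D$. Let $\Pi(u)=\sum_{j\le D}\lambda^jA_ju^{\otimes2j}$ take values in $(\R^{d'})^{\otimes2r}$, where $\|A_j\|=O(1)$ and $\|A_j\|_\Fr^2=O(M_j)$. For most $u$, every $k'$-sparse unit vector $v$ satisfies
\[
\la\Pi(u),v^{\otimes2r}\ra^2\le O(d^2)\max_{0\le\ell\le2j\le2D}\ \kappa^{2j-\ell}\mu^\ell\min\big\{M_j(k/d)^\ell,\ k^\ell,\ k'^{\,2r},\ k'^{\,\ell}\big\}.
\]
\end{proposition}

\begin{proof}
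By Lemma \ref{lem:decomp}, $\Pi$ is a sum of $O(1)$ terms $A\Psi_\ell$ with $A=A_jL_{j\ell}$. Fix one of them and put $b=\mu^\ell\kappa^{2j-\ell}$. Then $\|A\|^2=O(b)$ and $\|A\|_\Fr^2=O(bM_j)$. By \eqref{e:Psi},
\[
\E\|A\Psi_\ell\|^2=O(b)\min\{M_j(k/d)^\ell,\ k^\ell\}.
\]
Markov's inequality gives the first two bounds, with failure probability $d^{-2}$.

For the third bound, apply Lemma \ref{lem:tail} to the polynomially many rows of $A$. This gives $\|A\Psi_\ell\|_\infty^2=O(b\log^\ell d)$. It remains to note that $\|v^{\otimes2r}\|_1^2\le k'^{\,2r}$.

For the fourth bound, take a $d^{-D}$-net of the $k'$-sparse unit vectors, of size $\exp(O(k'\log d))$. Apply Lemma \ref{lem:tail} to the vectors $A^\top v^{\otimes2r}$ with $v$ in the net. This gives $\la A\Psi_\ell,v^{\otimes2r}\ra^2=O(b)(k'\log d)^\ell$ on the net. We always have $\|A\Psi_\ell\|=O(\sqrt b\,d^D)$, so moving to the nearest net point changes the inner product by $O(\sqrt b)$.
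\end{proof}

\section{Proof of the Monotonicity Theorem}\label{sec:mono}

\begin{proof}[Proof of Theorem \ref{thm:mono}]
By averaging, fix a string $\omega$ for which the error is at most $\epsilon$, and make it part of the advice. Write $Z=R(Y)$ for the output. Let $\epsilon_0$ and $\epsilon_u$ be the two distances in Definition \ref{def:red}. Under $Q_0$ and under every $Q_v$, the data have norm at most a fixed polynomial with probability $1-o(1)$. We make $R$ output $0$ whenever this bound is exceeded. Then $\epsilon_0+\avg_u\epsilon_u\le\epsilon+o(1)$.

Fix an even $r\ge2$ and take $\Phi$ and $s$ from Lemma \ref{lem:probe}. We have $\|\Phi(Z)\|\le d^C$ for a constant $C$. Let $D$ be the constant that Proposition \ref{prop:poly} gives for this $C$.

\paragraph{Step 1: The null case bounds the coefficients.}
Let $w_0(z)\in[0,1]$ be the density of the measure $\min\{R(P_0),Q_0\}$ with respect to $R(P_0)$. Then $\E_0w_0(Z)=1-\epsilon_0$. The null law of $(Y,Z)$, weighted by $w_0(Z)$, satisfies the assumption of Lemma \ref{lem:level}. The matrices
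\[
B_j=\E_0\big[w_0(Z)\Phi(Z)H_j(Y)^\top\big]
\]
have $d'^{\,2r}$ rows. Hence $\|B_j\|\le1$ and $\|B_j\|_\Fr^2=O(\min\{d'^{\,2r},m^s,m'^{\,j}\})$. By Lemma \ref{lem:mom}, the function $\Pi(u)=\sum_{j\le D}B_j\,\E_uH_j$ has the form required in Proposition \ref{prop:size}, with
\[
M_j=\min\{d'^{\,2r},m^s\}\ \text{ for a $\Cov$ source},\qquad M_j=\min\{d'^{\,2r},m^s,m'^{\,j}\}\ \text{ for a $\Wig$ source}.
\]

\paragraph{Step 2: The weighted moments are given by $\Pi$.}
Apply Lemma \ref{lem:filter} to $X=(Y,Z)$ under the null. As test functions use the constant $1$ and all entries of $\Phi(z)H_j(y)^\top$ for $j\le D$. We obtain an efficient weight $w(y,z)$.

The algorithm $F=w(Y,Z)\Phi(Z)$ is efficient and satisfies $\|F\|\le d^C$. Each entry of $\widehat F_j-B_j$ is at most $\delta$ in absolute value. The dimensions of these matrices and the norms $\|\E_uH_j\|$ are polynomially bounded. So if $\delta$ is a small enough inverse polynomial, Proposition \ref{prop:poly} gives
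\begin{equation}\label{e:approx}
\|\E_uF-\Pi(u)\|\le2\qquad\text{for most }u .
\end{equation}

\paragraph{Step 3: The planted case makes them large.}
Apply Hypothesis \ref{h:spca} to the test that accepts with probability $w(Y,Z)$. It gives
\[
\avg_u\E_uw=\E_0w+o(1)=1-\epsilon_0+o(1).
\]
For $v=\phi(u)$ we have $\E_u[w\,\mathbf 1\{Z\in\mathcal A_v\}]\ge\E_uw-\epsilon_u-o(1)$. The average of the right side is at least $1-\epsilon-o(1)$. The left side is at most $1$, so it is at least $(1-\epsilon)/2$ for a constant fraction of all $u$. For these $u$, Lemma \ref{lem:probe} and $0\le w\le1$ give
\[
\la\E_uF,\bar v^{\otimes2r}\ra\ge\Omega(\lambda'^r)-O(1).
\]
Some such $u$ also satisfies \eqref{e:approx} and the conclusion of Proposition \ref{prop:size}. Therefore
\begin{equation}\label{e:master}
\lambda'^{\,2r}\le O(d^2)\max_{0\le\ell\le2j\le2D}T_{j\ell},\qquad
T_{j\ell}=\kappa^{2j-\ell}\mu^\ell\min\big\{M_j(k/d)^\ell,\ k^\ell,\ k'^{\,2r},\ k'^{\,\ell}\big\}.
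\end{equation}

\paragraph{Step 4: Comparing exponents.}
In each case below we bound $T_{j\ell}$ and take $\log_d$ of \eqref{e:master}. We let $d\to\infty$, divide by $2r$, and then let $r\to\infty$. This removes the factor $O(d^2)$.

The first two terms of the minimum give
\[
T_{j\ell}\le(\lambda/d)^\ell\min\{M_j,d^\ell\}\le(\lambda/d)^\ell M_j^\beta d^{(1-\beta)\ell}=M_j^\beta\,d^{o(1)}.
\]
With $M_j\le d'^{\,2r}$ this proves (a). For a $\Wig$ target we have $M_j\le m^r$, which proves (d).

Since $\mu=k^{\beta/\alpha-1+o(1)}$, the second and third terms give
\[
T_{j\ell}\le\mu^\ell(k^\ell)^{1-\beta/\alpha}(k'^{\,2r})^{\beta/\alpha}=k'^{\,2r\beta/\alpha}d^{o(1)}.
\]
This proves (b).

Since $\mu\le1$, the last two terms give $T_{j\ell}\le\max\{1,\mu k'\}^{2r}$. Hence $c\beta'\le\max\{0,\beta-\alpha+c\alpha'\}$. As $\beta'>0$, this proves (c).

For (e), write $m'=d^{\tau+o(1)}$ with $\tau<2$, and $\kappa=d^{-\zeta+o(1)}$ with $\zeta>0$. We have
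\[
T_{j\ell}\le\kappa^{2j-\ell}(\lambda/d)^\ell\min\{m'^{\,j},\ d'^{\,2r},\ d^\ell\}.
\]
Put $x=\min\{\zeta,\beta\}$ and $y=\beta-x(1-\tau/2)$. Both are positive, and $x+y<1$. Bound the minimum by the geometric mean with weights $x$, $y$ and $1-x-y$. Then
\[
\log_dT_{j\ell}\le2rcy+(2j-\ell)(x\tau/2-\zeta)+o(1)\le2rcy+o(1).
\]
So $\beta'\le y<\beta$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cov}, item 3]
Fix $\omega$ as above, and let $Z$ be the vector of hyperedge indicators of the output. Apply Proposition \ref{prop:poly} to $F=dZ$ and use Lemma \ref{lem:mom}. For most $u$, every hyperedge $e$ satisfies
\[
\E_uZ_e-\E_0Z_e=\sum_{1\le j\le D}\la a_{ej},\lambda^ju^{\otimes2j}\ra+O(1/d).
\]
Here the vectors $a_{ej}$ do not depend on $u$, and $\|a_{ej}\|=O(1)$ by Bessel's inequality. By Lemmas \ref{lem:decomp} and \ref{lem:tail}, for most $u$ the sum is $O(\kappa\log^Dd)=o(1)$ for all $e$ at once. A reduction with error $o(1)$ would make the left side equal to $1-q-o(1)$ for $e\subseteq\phi(u)$.
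\end{proof}

\section{Reductions to Planted Clique}\label{sec:graph}

Encode a graph as $Y\in\{\pm1\}^{\binom{[d]}2}$, and let $Y_U$ denote its restriction to the pairs inside $U$. For any $X\subseteq[d]$, let $P_X$ be the law with edge probability $p$ inside $X$ and $1/2$ elsewhere, and let $\E_X$ be the corresponding expectation. The signal is a uniform $k$-set $S$. We use the Fourier expansion $f=\sum_H\widehat f(H)\prod_{e\in H}Y_e$ over edge sets $H$, and $V(H)$ is the set of endpoints of $H$.

Fix $\eta>0$ such that $\sigma=1-\alpha-\eta>1/2$. For a fixed set $J$ of size $O(d^\eta)$ and a constant integer $x$,
\begin{equation}\label{e:hit}
\Pr\big[|S\cap J|\ge x\big]\le(|J|k/d)^x=O(d^{-\sigma x}).
\end{equation}

\subsection{Efficient Statistics Are Juntas of the Signal}

\begin{proposition}[Junta Rigidity]\label{prop:junta}
Assume Hypothesis \ref{h:pc}. Suppose an efficient algorithm maps $Y$ to at most $d^C$ bits, and let $f_i(Y)$ be the probability that bit $i$ equals $1$. There are a constant $D$ and sets $J_i\subseteq[d]$ of size at most $Dd^\eta$ such that, for most $S$,
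\[
\max_i|S\cap J_i|\le D\qquad\text{and}\qquad\max_i\big|\E_Sf_i-\E_{S\cap J_i}f_i\big|=o(1).
\]
\end{proposition}

\begin{proof}
Let $d_0=\lceil d^{1-\eta}\rceil$ and $\rho=d_0/d$. Fix an integer $D>C/\eta$, and let $U$ be a uniform $d_0$-subset of $[d]$. For $f=f_i$, put $a_V=\sum_{H:V(H)=V}\widehat f(H)^2$, so that $\sum_Va_V\le1$. Define
\[
J=J_i=\Big\{x\in[d]:\sum_{V\ni x,\ |V|\le D}a_V\ge\rho\Big\}.
\]
Then $|J|\le D/\rho\le Dd^\eta$. Since $\sigma>\eta$, the first claim follows from \eqref{e:hit} and a union bound.

\paragraph{Step 1: A bound under the null.}
Let
\[
\Delta_i(Y_U,U)=\E_0[f\mid Y_U]-\E_0[f\mid Y_{U\cap J}]=\sum_{V(H)\subseteq U,\ V(H)\not\subseteq J}\widehat f(H)\prod_{e\in H}Y_e .
\]
Since $\Pr[V\subseteq U]\le\rho^{|V|}$, the part of this sum with $|V(H)|>D$ has second moment at most $\rho^D$. Given $U$, the remaining part is a polynomial of degree at most $D^2$. Its squared $L^2$ norm is $N_U=\sum a_V$, summed over $V\subseteq U$ with $V\not\subseteq J$ and $|V|\le D$. We claim that
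\[
\E N_U^D\le\sum_{V_1,\dots,V_D}a_{V_1}\cdots a_{V_D}\,\rho^{|V_1\cup\dots\cup V_D|}\le(\rho+D^2\rho)^D,
\]
where each $V_b$ has size at most $D$ and is not contained in $J$.

To see this, sum over $V_b$ with the earlier sets fixed. The sets that add a new vertex to the union contribute a factor of at most $\rho$ in total. Every other set contains one of the at most $D^2$ earlier vertices that lie outside $J$. By the definition of $J$, these sets have total weight at most $D^2\rho$. This proves the claim.

By hypercontractivity, the remaining part has $2D$-th moment $O(\rho^D)$. Markov's inequality, applied to both parts, gives $\Pr[|\Delta_i|>1/\log d]=O(\rho^D\log^{2D}d)$. Since $\eta D>C$, under the null we have $\max_i|\Delta_i|\le1/\log d$ with probability $1-o(1)$.

\paragraph{Step 2: Transfer to the planted law.}
The problem $\PDS(d_0,k,p)$ is obtained from $\PDS(d_0,k,1)$ by resampling each edge with probability $2-2p$. Since $\alpha/(1-\eta)<1/2$, Hypothesis \ref{h:pc} says that efficient tests for it have advantage $o(1)$.

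Consider the following test. Embed the input in $[d]$ by a random injection, with image $U$. Estimate every $\Delta_i$ to within $1/\log d$ by sampling the other edges. Accept if some estimate exceeds $2/\log d$ in absolute value. By Step 1 the test accepts null inputs with probability $o(1)$, so the same is true of planted inputs. As $|\Delta_i|\le1$, it follows that $\E\max_i|\Delta_i|=o(1)$ on planted inputs.

On planted inputs, the embedded planted set $S\subseteq U$ is a uniform $k$-subset of $[d]$, and
\[
\E[\Delta_i\mid S,U]=\E_Sf_i-\E_{S\cap J_i}f_i .
\]
The second claim now follows from the inequalities of Jensen and Markov.
\end{proof}

\subsection{Proof of Theorem \ref{thm:graph}}

Fix a string $\omega$ for which the error is $o(1)$. Let $Z_e\in\{0,1\}$ indicate hyperedge $e$ of the output, and put $f_e(Y)=\E[Z_e\mid Y]$. Apply Proposition \ref{prop:junta}, and write $S'=\phi(S)$ and $X_e=S\cap J_e$. For most $S$, uniformly over hyperedges $e\subseteq S'$,
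\begin{equation}\label{e:edge}
|X_e|\le D,\qquad\E_{X_e}(1-f_e)=o(1),\qquad\E_0f_e=q+o(1).
\end{equation}

\paragraph{Step 1: $p=1$.}
If $p<1$, then $P_{X_e}\ge(2-2p)^{D^2}P_0$ as measures. So $\E_{X_e}(1-f_e)\ge(2-2p)^{D^2}(1-q-o(1))$, which contradicts \eqref{e:edge}. From now on $p=1$, and $P_X$ is $P_0$ conditioned on $X$ being a clique.

\paragraph{Step 2: An output clique needs many planted vertices.}
Fix a constant $s\ge t$. For $T\subseteq S'$ of size $s$, let $X_T=\bigcup_{e\subseteq T}X_e$. This set has size $O(1)$, so $P_{X_T}\le O(1)\,P_{X_e}$ for every $e\subseteq T$. By \eqref{e:edge}, on an input from $P_{X_T}$ the set $T$ is a clique of the output with probability $1-o(1)$. On a null input this probability is $q^{\binom st}+o(1)$. Since $P_0\ge2^{-\binom{|X_T|}2}P_{X_T}$, for large $d$ we get
\begin{equation}\label{e:lower}
\binom{|X_T|}2\ge\binom st\log_2\frac1q-1 .
\end{equation}

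\paragraph{Step 3: $t=2$.}
Suppose $d'\le d^C$. We have $X_T=S\cap J_T$, where $J_T=\bigcup_{e\subseteq T}J_e$ has size $O(d^\eta)$ and does not depend on $S$. There are at most $d^{Cs}$ sets $T\subseteq[d']$ of size $s$. By \eqref{e:hit}, for most $S$ all of them satisfy $|S\cap J_T|\le Cs/\sigma$. If $t\ge3$, this contradicts \eqref{e:lower} when the constant $s$ is large. So $t=2$.

\paragraph{Step 4: The bound on $k'$.}
Let $w_0$ be the density of $\min\{R(P_0),Q_0\}$ with respect to $R(P_0)$, and put
\[
f_e^0(Y)=\E[w_0(Z)(Z_e-q)\mid Y].
\]
Since $\E_0(1-w_0)=o(1)$, the Fourier coefficients of $f_e$ and $f_e^0$ at nonempty $H$ differ by $o(1)$, uniformly. Call a pair $(e,H)$ \emph{heavy} if $H\ne\emptyset$ and $|\widehat{f_e^0}(H)|\ge(1-q)2^{-D^2-1}$. This notion does not depend on $S$. By \eqref{e:edge}, every $e\subseteq S'$ satisfies
\[
\sum_{H\ne\emptyset,\ V(H)\subseteq X_e}\widehat{f_e}(H)=\E_{X_e}f_e-\E_0f_e=1-q-o(1).
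\]
The sum has at most $2^{D^2}$ terms. So each $e\subseteq S'$ belongs to a heavy pair with $V(H)\subseteq S$.

We now count the heavy pairs. Each input graph $y$ has null probability at least $2^{-N}$, where $N=d^2$. For a unit vector $a$, Jensen's inequality and the sub-Gaussian moment bound give
\[
\Big|\sum_ea_ef^0_e(y)\Big|\le\Big(2^N\,\E_{Z\sim Q_0}\Big|\sum_ea_e(Z_e-q)\Big|^N\Big)^{1/N}=O(\sqrt N).
\]
Thus $\sum_ef_e^0(y)^2=O(d^2)$, and this sum is also at most $d'^{\,2}$. By Parseval's identity there are $O(\min\{d,d'\}^2)$ heavy pairs. Each has $V(H)\subseteq S$ with probability at most $(k/d)^2$. Taking expectations over $S$ gives
\[
\binom{k'}2=O\big(\min\{d,d'\}^2k^2/d^2\big),
\]
which is the claimed bound.

\paragraph{Step 5: $q\ge1/2$.}
Suppose $q<1/2$. Since $1/\sigma<2$, we can fix an even $s$ so large that
\begin{equation}\label{e:s}
\binom s2\ge2(s-2)>\frac s\sigma,\qquad\binom{s+D}2<\binom s2\log_2\frac1q-1 .
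\end{equation}
By Step 4, $S'$ is a clique in the fixed graph formed by the $O(d^2)$ edges that belong to heavy pairs. An $s$-clique is determined by any one of its perfect matchings, so this graph has $O(d^s)$ cliques of size $s$. By \eqref{e:hit}, for most $S$ every $s$-set $T\subseteq S'$ has $|X_T|\le s/\sigma$. Together with \eqref{e:lower} and \eqref{e:s}, this gives
\begin{equation}\label{e:window}
s+D<|X_T|<2(s-2)\qquad\text{for every $s$-set }T\subseteq S'.
\end{equation}

We show that \eqref{e:window} is impossible, using the canonical Ramsey theorem of Erd\H os and Rado \cite{ER50}. It states that for every $L$, any coloring of the pairs of a sufficiently large ordered set, with any number of colors, is canonical on some $L$-subset. Canonical means constant, or injective, or an injective function of the smaller endpoint, or an injective function of the larger endpoint.

For $e\subseteq S'$ the set $X_e$ is nonempty by \eqref{e:edge}. List it as $x_1(e),\dots,x_D(e)$, with repetitions if needed. Apply the theorem to these $D$ colorings in turn. Since $k'\to\infty$, we obtain an arbitrarily large subset of $S'$ on which all of them are canonical.

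If one coloring is injective, then $|X_T|\ge\binom s2$ for any $s$-set $T$ in this subset, contrary to \eqref{e:window}. Otherwise, discard the first and last vertices of the subset. Each nonconstant coloring $x_b$ is then given by an injective function $g_b$ of one endpoint, defined at all remaining vertices. Let $A_i$ be the set of values $g_b(i)$. Each $A_i$ has at most $D$ elements and meets at most $D^2$ of the other sets $A_j$. So there is an $s$-set $T$ whose sets $A_i$ are pairwise disjoint and have a common size $a$.

The set $X_T$ contains $A_i$ for every $i\in T$ other than the smallest and the largest. It is contained in the union of the sets $A_i$, $i\in T$, and at most $D$ constant colors. Hence
\[
a(s-2)\le|X_T|\le as+D .
\]
Both $a\le1$ and $a\ge2$ contradict \eqref{e:window}. Therefore $q\ge1/2$. \qed

\begin{thebibliography}{DKWB24}

\bibitem[BB19]{BB19} M. Brennan and G. Bresler. Optimal average-case reductions to sparse PCA: from weak assumptions to strong hardness. \emph{COLT}, 2019. arXiv:1902.07380.

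\bibitem[BB20]{BB20} M. Brennan and G. Bresler. Reducibility and statistical-computational gaps from secret leakage. \emph{COLT}, 2020.

\bibitem[BBH18]{BBH18} M. Brennan, G. Bresler and W. Huleihel. Reducibility and computational lower bounds for problems with planted sparse structure. \emph{COLT}, 2018. arXiv:1806.07508.

\bibitem[BGP23]{BGP23} G. Bresler, C. Guo and Y. Polyanskiy. Algorithmic decorrelation and planted clique in dependent random graphs: the case of extra triangles. arXiv:2305.09995, 2023.

\bibitem[BH25]{BH25} G. Bresler and A. Harbuzova. Computational equivalence of spiked covariance and spiked Wigner models via Gram-Schmidt perturbation. \emph{COLT}, 2025.

\bibitem[BR13]{BR13} Q. Berthet and P. Rigollet. Complexity theoretic lower bounds for sparse principal component detection. \emph{COLT}, 2013.

\bibitem[DKWB24]{DKWB} Y. Ding, D. Kunisky, A. S. Wein and A. S. Bandeira. Subexponential-time algorithms for sparse PCA. \emph{Foundations of Computational Mathematics}, 2024.

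\bibitem[ER50]{ER50} P. Erd\H os and R. Rado. A combinatorial theorem. \emph{Journal of the London Mathematical Society}, 25:249--255, 1950.

\bibitem[HS24]{HS24} S. Hirahara and N. Shimizu. Planted clique conjectures are equivalent. \emph{STOC}, 2024.

\bibitem[HWX15]{HWX15} B. Hajek, Y. Wu and J. Xu. Computational lower bounds for community detection on random graphs. \emph{COLT}, 2015.

\bibitem[LZ20]{LZ20} Y. Luo and A. R. Zhang. Open problem: average-case hardness of hypergraphic planted clique detection. \emph{COLT}, 2020. arXiv:2009.05870.

\bibitem[NR25]{NR25} A. Nagda and P. Raghavendra. On optimal distinguishers for planted clique. arXiv:2505.01990, 2025.

\bibitem[NW26]{NW26} A. Nagda and A. S. Wein. From weak to strong testing in Gaussian models. arXiv:2609.36050, 2026.

\bibitem[O'D14]{OD14} R. O'Donnell. \emph{Analysis of Boolean Functions}. Cambridge University Press, 2014.

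\bibitem[TTV09]{TTV09} L. Trevisan, M. Tulsiani and S. Vadhan. Regularity, boosting, and efficiently simulating every high-entropy distribution. \emph{CCC}, 2009.

\end{thebibliography}

\end{document}
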